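\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\def\RR{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\ii{\mathrm{i}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal submanifolds of spheres]
{Minimal submanifolds of spheres with pinched curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 53C24, 58J50}
\keywords{Minimal submanifold; Simon's conjecture; curvature pinching;
Weitzenb\"ock formula; eigenvalue comparison}

\begin{abstract}
We first prove all cases of Simon's conjecture on the curvature gaps of closed
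minimal surfaces in spheres, by means of a two-sided eigenvalue estimate.
We then treat closed minimal submanifolds of any dimension $n\ge3$ and any
codimension. If the sectional curvature is positive, sufficiently pinched and
not constant, it takes values on both sides of one of the numbers
$n/(s(s+n-1))$. Consequently, in each dimension, the analogue of Simon's
conjecture holds for all but finitely many gaps.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $M$ be a closed connected $n$-dimensional Riemannian manifold, $n\ge2$, and
let $\phi:M\to\SS^N\subset\RR^{N+1}$ be an isometric immersion into the unit
sphere. It is \emph{minimal} precisely when
\begin{equation}\label{Tak}
\Delta\phi=-n\phi
\end{equation}
(see \cite{Ta}). For integers $s\ge1$, put
\[
\Lambda_s=s(s+n-1)\quad\text{and}\quad K(n,s)=\frac{n}{\Lambda_s}.
\]
The spherical harmonics of degree $s$ give the \emph{standard} minimal immersion
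of the round $n$-sphere of curvature $K(n,s)$. By \eqref{Tak}, applied on the
universal cover, no other positive constant curvature occurs. For $n=2$, Calabi
\cite{Cal} showed that every minimal isometric immersion of a round sphere is
congruent to a standard one in a great subsphere. For $n\ge3$ there are many
others, by do Carmo and Wallach \cite{dCW}.

In 1980, Simon conjectured that a closed minimal surface whose curvature stays
between two consecutive values $K(2,s+1)$ and $K(2,s)$ has constant curvature
(see \cite{KS,LS}). The case $s=1$ was proved by Benko, Kothe, Semmler and Simon
\cite{BKSS}, and the case $s=2$ by Kozlowski and Simon \cite{KS}. The case $s=3$
is the subject of recent work of Ding, Ge and Li \cite{DGL1,DGL2}. For results
under extra hypotheses, see \cite{BJRW,LS}. The same question can be asked for
the sectional curvature $K$ in any dimension, and Itoh \cite{It} answered it
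for $s=1$.

Our first theorem confirms Simon's conjecture for every $s$.

\begin{theorem}\label{Simon}
Let $M$ be a closed connected minimal surface in $\SS^N$. If
\begin{equation}\label{gap2}
\frac{2}{(s+1)(s+2)}\le K\le\frac{2}{s(s+1)}
\end{equation}
for some integer $s\ge1$, then $K$ is identically equal to one of the two bounds.
Hence the immersion lifts to a standard immersion of a round sphere.
\end{theorem}

This follows from an intrinsic estimate. Throughout, $K_{\min}$ and $K_{\max}$
are the extreme values of $K$ over all tangent planes at all points.

\begin{theorem}\label{Eig}
Let $g$ be a metric on $\SS^2$ with nonconstant curvature, and let
$0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta_g$.
If $l\ge1$ and $l^2\le j\le l^2+2l$, then
\[
l(l+1)K_{\min}<\lambda_j<l(l+1)K_{\max}.
\]
\end{theorem}

Our proof resembles a step in the work of Cao and Wu \cite{CW} on pinched
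shrinking Ricci solitons, which follows Catino \cite{Cat}. They take the
trace-free symmetrized derivative $F$ of a trace-free symmetric $2$-tensor,
integrate $|F|^2$, commute derivatives, and estimate the resulting curvature
term by the pinching. We use a similar identity for tensors of every rank. On a surface
it is the commutation formula of Guillemin and Kazhdan \cite{GK}, and
consecutive ranks can be compared by the min-max principle. This counting
scheme, and the lower bound in Theorem \ref{Eig}, are due to Lin, Wang and Xu
\cite{LWX}. We include a proof of both bounds. Once the upper bound is added,
Theorem \ref{Simon} is a short step, which may have been observed independently.

Our second goal, which occupies most of the paper, is a gap theorem in higher
dimensions. There the commutation formula contains an additional curl term and
the counting scheme breaks down.

\begin{theorem}\label{High}
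For every $n\ge3$ there is $\delta=\delta(n)\in(0,1)$ with the following property.
Let $M$ be a closed connected $n$-dimensional minimal submanifold of $\SS^N$, with
$N$ arbitrary, such that
\[
K_{\min}\ge(1-\delta)K_{\max}>0.
\]
Then there is an integer $s\ge1$ such that either $K\equiv K(n,s)$ or
\[
K_{\min}<K(n,s)<K_{\max}.
\]
\end{theorem}

Since $K(n,s+1)/K(n,s)\to1$ as $s\to\infty$, we obtain the following.

\begin{corollary}\label{Cor}
For every $n\ge3$ there is $s_0(n)$ such that, for $s\ge s_0(n)$, every closed
connected $n$-dimensional minimal submanifold of a unit sphere with
\begin{equation}\label{gapn}
K(n,s+1)\le K\le K(n,s)
\end{equation}
has constant curvature $K(n,s+1)$ or $K(n,s)$.
\end{corollary}

\begin{remark}
Three points about the scope of these results should be noted.
\begin{itemize}
\item[(1)] Submanifolds are only assumed to be immersed. Nothing is assumed about
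the normal bundle, and the scalar curvature need not be constant.

\item[(2)] The constant $\delta(n)$ comes from a compactness argument and is not
explicit. For $n\ge3$ we do not settle the gaps with $2\le s<s_0(n)$.

\item[(3)] The second alternative in Theorem \ref{High} occurs with arbitrarily
good pinching. Take a unit vector of weight $r>0$ in the irreducible representation
of $SU(2)$ of dimension $l+1$. In the usual left-invariant frame, its orbit has
the metric $\mathrm{diag}(r^2,c,c)$ with $2c=l(l+2)-r^2$, and it satisfies
\eqref{Tak}. This Berger metric is round only if $3r^2=l(l+2)$, while
$K_{\min}/K_{\max}\to1$ when $l\to\infty$ and $r/l\to1/\sqrt3$. These examples
also show that $K$ cannot be replaced by the normalized scalar curvature in
\eqref{gapn}.
\end{itemize}
\end{remark}

The proof of Theorem \ref{High} has two steps. First, we combine Weinstein's
averaging method \cite{We} with an integral formula on great $2$-spheres. This
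shows that for large $s$ the curvature concentrates at one end of the interval
\eqref{gapn}. Second, we prove rigidity at that end. The one-sided curvature
bound makes the mean trace of the metric perturbation large, whereas the
immersion expresses this mean trace as a quadratic quantity whose leading terms
cancel in pairs.

Section \ref{pre} collects the commutation formula, a gauge for almost round
metrics, and some facts about operators on spheres. Theorems \ref{Simon} and
\ref{Eig} are proved in Section \ref{surf}. Section \ref{circ} deals with
averages along great circles, and Section \ref{ones} with one-sided rigidity.
These are combined in Section \ref{gap} to give Theorem \ref{High}.

\section{Preliminaries}\label{pre}

The first subsection below is all that is needed for surfaces. The other two
prepare for the case $n\ge3$.

\subsection{Trace-free symmetric tensors on surfaces}
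Let $g$ be a metric on $\SS^2$. In a conformal coordinate, $g=e^{2w}|dz|^2$ and
$K=-4e^{-2w}w_{z\bar z}$. For $k\ge0$, let $\Omega_k$ be the space of smooth
differentials $u\,dz^k$, with pointwise norm $e^{-kw}|u|$ and the associated
$L^2$ product. For $k\ge1$, taking real parts identifies $\Omega_k$ with the
trace-free symmetric $k$-tensors. Up to a constant factor, the trace-free
symmetrized derivative is then
\[
D_k:\Omega_k\to\Omega_{k+1},\qquad
D_k(u\,dz^k)=2e^{2kw}\partial_z(e^{-2kw}u)\,dz^{k+1}.
\]
Thus $D_2$ is the analogue of the tensor $F$ in \cite{CW}. Integration by parts
gives
\[
D_k^*(v\,dz^{k+1})=-2e^{-2w}v_{\bar z}\,dz^k.
\]
The operators $P_k=D_k^*D_k$ are elliptic, self-adjoint and nonnegative, and
$P_0=-\Delta_g$.

\begin{lemma}\label{comm}
For $k\ge1$ we have
\begin{equation}\label{weitz}
D_{k-1}D_{k-1}^*=P_k+2kK.
\end{equation}
For $k\ge0$ we have $\ker D_k^*=0$ and $\dim_{\mathbb C}\ker D_k=2k+1$. A nonzero
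element of $\ker D_k$ has finitely many zeros.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{comm}]
On the coefficient $u$ of an element of $\Omega_k$,
\begin{align*}
D_{k-1}D_{k-1}^*u&=-4e^{-2w}\big(u_{z\bar z}-2kw_zu_{\bar z}\big),\\
D_k^*D_ku&=-4e^{-2w}\big(u_{z\bar z}-2kw_zu_{\bar z}-2kw_{z\bar z}u\big).
\end{align*}
Subtracting gives \eqref{weitz}. The kernel of $D_k^*$ consists of holomorphic
$(k+1)$-differentials, and these vanish on the Riemann sphere. Finally,
$D_k(u\,dz^k)=0$ means that $e^{-2kw}\bar u\,(\partial_z)^k$ is a holomorphic
section of the $k$th power of the tangent bundle, which is $\mathcal O(2k)$.
\end{proof}

\subsection{Almost round metrics}
Let $n\ge3$ and let $g_0$ be the unit round metric on $\SS^n$. When $n\ge3$, the
symbols $\nabla$, $\Delta$, $\tr$ and all norms refer to $g_0$ unless marked
otherwise. Integrals over $\SS^n$ use the round probability measure, and
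$\|\cdot\|$ is the $L^2$ norm. We work with sequences, suppress their index, and
discard finitely many terms when necessary. Constants $C$ are independent of the
index. For a metric $g$ on $\SS^n$, write
\[
h=g-g_0,\qquad \beta=g^{-1}-g_0^{-1},\qquad E=Ric_g-(n-1)g.
\]
We call a sequence of smooth metrics \emph{gauged} if $h\to0$ in $C^1$ and each
identity map $(\SS^n,g)\to(\SS^n,g_0)$ is harmonic. The second condition is
unchanged by scaling $g$. It says that on functions
\begin{equation}\label{lap}
\Delta_g=\Delta+\beta^{ab}\nabla_a\nabla_b.
\end{equation}

\begin{lemma}\label{gauge}
Consider a sequence of closed simply connected $n$-manifolds, $n\ge3$, with
$\sup|K-1|\to0$. Then a subsequence is isometric to a gauged sequence.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{gauge}]
By Klingenberg's injectivity radius estimate, Myers' theorem and
$C^{1,\alpha}$ compactness (see \cite[Chapters 11 and 12]{Pe}), a subsequence can
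be identified with $\SS^n$ so that $g\to g_0$ in $C^{1,\alpha}$.

For a small vector field $Y$, let $\Psi(x)=\exp_xY(x)$, and let $\tau_g(\Psi)$ be
the tension field of $\Psi:(\SS^n,g)\to(\SS^n,g_0)$. At $(g,Y)=(g_0,0)$, its
linearization in $Y$ is $J=2(n-1)-\Delta_H$, where $\Delta_H\ge0$ is the Hodge
Laplacian on $1$-forms. Since
\begin{equation}\label{nonres}
\Lambda_1<2(n-1)<\Lambda_2,
\end{equation}
the kernel of $J$ contains no nonzero gradient, and so it is the space
$\mathfrak k$ of Killing fields. Consider the equation
\[
\tau_g(\Psi)=Z\circ\Psi,\qquad Y\in C^{2,\alpha}\cap\mathfrak k^\perp,\quad
Z\in\mathfrak k,
\]
with both sides parallel transported from $\Psi(x)$ to $x$. Its linearization
$(Y,Z)\mapsto JY-Z$ is an isomorphism onto $C^\alpha$. The implicit function
theorem gives solutions with $Y\to0$ in $C^{2,\alpha}$. Rotations of the target
preserve energy, so $\int\<\tau_g(\Psi),Z\circ\Psi\>\,dv_g=0$. Hence $\Psi$ is
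harmonic, and therefore smooth. The metrics $(\Psi^{-1})^*g$ are gauged.
\end{proof}

\begin{lemma}\label{ell}
Along a gauged sequence, for each fixed $p\in(1,\infty)$,
\begin{gather}
\|h\|_{W^{2,p}}\le C\|E\|_{L^p},\label{w2p}\\
\Big|\int\tr E+(n-1)\int\tr h\Big|\le C\|E\|^2.\label{mean}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ell}]
The DeTurck vector field vanishes, so the Ricci--DeTurck formula
\cite[Lemma 2.1]{Shi} reads
\[
2Ric_g=-g^{ab}\nabla_a\nabla_bh+2(\tr_gg_0)g-2g_0+O(|\nabla h|^2).
\]
Since $\tr_gg_0=n-\tr h+O(|h|^2)$, this gives
\begin{equation}\label{lin}
2E=-\Delta h+2h-2(\tr h)g_0+O\big(|h||\nabla^2h|+|\nabla h|^2+|h|^2\big).
\end{equation}
The linear part acts as $-\Delta+2$ on trace-free tensors and as $-\Delta-2(n-1)$
on the trace. By \eqref{nonres}, it is invertible from $W^{2,p}$ to $L^p$. The
error has $L^p$ norm at most $C\|h\|_{C^1}\|h\|_{W^{2,p}}$ and can be absorbed,
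which proves \eqref{w2p}. For \eqref{mean}, integrate the trace of \eqref{lin}
and use \eqref{w2p} with $p=2$.
\end{proof}

\subsection{Operators on the round sphere}
Write $u_j$ for the component of a function $u$ in the spherical harmonics of
degree $j$, and define $Au=\sum_jju_j$. Then $-\Delta=A(A+n-1)$, and
\[
A=\sqrt{-\Delta+\tfrac{(n-1)^2}{4}}-\tfrac{n-1}{2}
\]
is a classical pseudodifferential operator with principal symbol $|\xi|$. Let
$X$ be the generator of the geodesic flow $\Phi_t$ on the unit tangent bundle.
For a smooth function $a$ on this bundle, $\Op(a)$ denotes a fixed classical
operator of order $0$ with principal symbol $a$. A symmetric $2$-tensor $\sigma$
is also regarded as the function $v\mapsto\sigma(v,v)$. We need the following
standard facts (see \cite{Tay}).

\begin{proposition}\label{psi}
\
\begin{enumerate}
\item An operator of order $m$ is bounded from $H^r$ to $H^{r-m}$ for all $r$.
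\item Modulo operators of order $-1$, we have $\Op(a)\Op(b)=\Op(ab)$,
$\Op(a)^*=\Op(\bar a)$ and $[A,\Op(a)]=\Op(-\ii Xa)$.
\item If $c>\sup|a|$, then
$\|\Op(a)u\|^2\le c^2\|u\|^2+C\|u\|\,\|u\|_{H^{-1}}$ for all $u$.
\item (Egorov's theorem.) For each real $t$, the operator
$e^{\ii tA}\Op(a)e^{-\ii tA}$ is classical of order $0$.
\end{enumerate}
\end{proposition}

These operators act componentwise on maps into $\mathbb C^{N+1}$. Summing over
components shows that all the bounds hold with constants independent of $N$.

\section{Pinching estimates for Gauss curvature}\label{surf}

In this section we apply \eqref{weitz} once for each rank $k=1,\dots,l$.

\begin{proof}[Proof of Theorem \ref{Eig}]
Let $\mu_1(P)\le\mu_2(P)\le\cdots$ denote the eigenvalues of an operator $P$,
with complex multiplicity. The operators $D_{k-1}^*D_{k-1}$ and $D_{k-1}D_{k-1}^*$
have the same positive eigenvalues with the same multiplicities. By Lemma
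\ref{comm}, their kernels have dimensions $2k-1$ and $0$, and hence
\begin{equation}\label{shift}
\mu_{m+2k-1}(P_{k-1})=\mu_m(P_k+2kK)\qquad(k,m\ge1).
\end{equation}
Put $m_k=j+1-k^2$ and $\nu_k=\mu_{m_k}(P_k)$ for $0\le k\le l$. Then
$\nu_0=\lambda_j$. Also $\nu_l=0$, because $1\le m_l\le2l+1$. Since
$m_{k-1}=m_k+2k-1$, identity \eqref{shift} gives
$\nu_{k-1}=\mu_{m_k}(P_k+2kK)$. The min-max principle now yields
\begin{equation}\label{step}
2kK_{\min}\le\nu_{k-1}-\nu_k\le2kK_{\max}\qquad(1\le k\le l).
\end{equation}

We claim that both inequalities are strict for $k=l$. Every $u\in\ker D_l$ of
unit $L^2$ norm has finitely many zeros, and $K$ is not constant. So
\begin{equation}\label{strict}
K_{\min}<\int K|u|^2dv_g<K_{\max}.
\end{equation}
Using the $(2l+1)$-dimensional space $\ker D_l$ as a test space, we get
$\nu_{l-1}<2lK_{\max}$. If $u$ is a unit first eigensection of $P_l+2lK$, then
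\[
\nu_{l-1}\ge\int|D_lu|^2dv_g+2l\int K|u|^2dv_g>2lK_{\min}.
\]
The last inequality is clear if $D_lu\ne0$, and follows from \eqref{strict}
otherwise. This proves the claim. Summing \eqref{step} over $k$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Simon}]
Since $K>0$, the universal cover of $M$ is a $2$-sphere. By \eqref{Tak}, it has
$\lambda_j=2$ for some $j\ge1$. Let $l=\lfloor\sqrt j\rfloor$. If $K$ were not
constant, Theorem \ref{Eig} and \eqref{gap2} would give
\[
K(2,s+1)\le K_{\min}<K(2,l)<K_{\max}\le K(2,s).
\]
Then $s<l<s+1$, which is impossible. So $K$ is constant, and it equals $K(2,l)$.
By \eqref{gap2}, $l$ is $s$ or $s+1$. The last assertion is Calabi's theorem.
\end{proof}

\section{Integral pinching estimates along great circles}\label{circ}

From now on $n\ge3$. For a symmetric $2$-tensor $H$ on $\SS^n$, a tangent plane
$\Pi$ and a unit speed great circle $\gamma$, define
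\[
\kappa_H(\Pi)=\frac{d}{dt}\Big|_{t=0}K_{g_0+tH}(\Pi),\qquad
\widehat H(\gamma)=-\frac1{2\pi}\int_0^{2\pi}H(\gamma',\gamma')\,dt.
\]
The first expression is a linear differential operator of order two in $H$, so it
makes sense for $H\in W^{2,p}$. Both quantities equal $1$ when $H=-g_0$.

The next formula shows that $\widehat H$ is an average of $\kappa_H$. It will
serve as a high frequency substitute for Theorem \ref{Eig}.

\begin{lemma}\label{funk}
Let $H$ be smooth, let $\Sigma$ be a great $2$-sphere with its usual area
measure $dS$, and let $\gamma\subset\Sigma$ be the great circle with pole
$e\in\Sigma$. Then
\[
\widehat H(\gamma)=\frac1{2\pi}\int_\Sigma\kappa_H(T_x\Sigma)\,|\<x,e\>|\,dS(x).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{funk}]
The second fundamental form of $\Sigma$ in $g_0+tH$ is $O(t)$. By the Gauss
equation, $\kappa_H(T\Sigma)$ is the first variation of the Gauss curvature of
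$\Sigma$. So we may work on $\Sigma$. There $D_1$ is surjective by Lemma
\ref{comm}, and hence $H=2wg_0+\mathcal L_Yg_0$ for a function $w$ and a vector
field $Y$. Both sides of the formula vanish for $\mathcal L_Yg_0$. For $H=2wg_0$
we have $\kappa_H=-(\Delta_\Sigma+2)w$. As a distribution,
$(\Delta_\Sigma+2)|\<x,e\>|$ is twice the length measure of $\gamma$. Thus both
sides equal $-\frac1\pi\int_\gamma w$.
\end{proof}

\begin{lemma}\label{dich}
Let $H\in W^{2,p}$, $p>n$, satisfy $0\le\kappa_H\le2$ almost everywhere. Then
$\widehat H\equiv0$, or $\widehat H\equiv2$, or $\sup|1-\widehat H|<1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{dich}]
Suppose first that $H$ is smooth. Since $\int_\Sigma|\<x,e\>|\,dS=2\pi$, Lemma
\ref{funk} gives $0\le\widehat H\le2$. Let $\gamma_1,\gamma_2$ lie on a common
great $2$-sphere $\Sigma$, and let $e$ be a pole of $\gamma_1$. For $t>0$, the
band $\{|\<x,e\>|<t\}$ has area at most $4\pi t$. Therefore
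\[
\widehat H(\gamma_2)\le\frac1{2\pi}\int_\Sigma\kappa_H\,dS
\le\frac{\widehat H(\gamma_1)}{t}+4t.
\]
These inequalities extend to general $H$. Indeed, average the rotations of $H$
against a smooth nonnegative approximate identity on $SO(n+1)$. The resulting
tensors are smooth, satisfy the same curvature bounds, and converge uniformly
to $H$.

Two great circles that meet lie on a common great $2$-sphere. Letting $t\to0$,
we see that if $\widehat H$ vanishes on a great circle, it vanishes on every
great circle meeting it. Any two great circles meet a common third one, so in
this case $\widehat H\equiv0$. The same argument for $-2g_0-H$ shows that
$\widehat H\equiv2$ if the value $2$ is attained. Otherwise the continuous
function $\widehat H$ takes values in a compact subset of $(0,2)$.
\end{proof}

\section{Rigidity under one-sided pinching}\label{ones}

A sequence of triples $(g,\phi,l)$ is called \emph{admissible} if the metrics $g$
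are gauged and have positive Ricci curvature, $l\ge1$ is an integer, and
$\phi:\SS^n\to\RR^{N+1}$ satisfies
\begin{equation}\label{adm}
|\phi|=1,\qquad \<d\phi,d\phi\>=\frac{\Lambda_l}{n}\,g,\qquad
\Delta_g\phi=-\Lambda_l\phi.
\end{equation}
Both $l$ and $N$ may vary along the sequence. A minimal immersion with induced
metric $\tilde g$ satisfies \eqref{adm} for any $l$, with $g=K(n,l)\tilde g$.

For a symmetric $2$-tensor $\sigma$ and a vector-valued function $u$, set
\[
T(\sigma)=\Lambda_l^{-1}\sigma^{ab}\nabla_a\nabla_b\phi,\qquad
S_l(u)=\sum_{j\ne l}c_j\|u_j\|^2,
\]
where
\[
c_j=\frac{l+n-1}{(j-l)(j+l+n-1)},\qquad |c_j|\le\frac1{|j-l|}.
\]

\begin{lemma}\label{basic}
Along an admissible sequence, $\|T(\sigma)\|\le C\|\sigma\|$ for all $\sigma$, and
\begin{gather}
(A-l)\phi=\frac{l+n-1}{A+l+n-1}\,T(l\beta),\qquad
\|(A-l)\phi\|\le Cl\|E\|,\label{first}\\
\int\tr h=nl\,S_l\big(T(\beta)\big).\label{trace}
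\end{gather}
If moreover $l\to\infty$ and $l\|E\|\le C$, then $\|\phi\|_{H^{-1}}\to0$, and for
each fixed smooth $\sigma$,
\begin{equation}\label{symb}
\|T(\sigma)+\Op(\sigma)\phi\|\to0.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{basic}]
Since $|d\phi|_g^2=\Lambda_l$ is constant and $Ric_g>0$, Bochner's formula gives
$|\mathrm{Hess}_g\phi|_g\le\Lambda_l$. As $h\to0$ in $C^1$, it follows that
$|\nabla^2\phi|\le C\Lambda_l$ pointwise. This is the bound for $T$.
By \eqref{lap} and \eqref{adm},
\begin{equation}\label{eqphi}
(-\Delta-\Lambda_l)\phi=\Lambda_lT(\beta).
\end{equation}
The factorization $-\Delta-\Lambda_l=(A-l)(A+l+n-1)$ and \eqref{w2p} give
\eqref{first}. Next, \eqref{adm} gives
$|d\phi|^2-\Lambda_l|\phi|^2=\frac{\Lambda_l}n\tr h$. Integrating and using
\eqref{eqphi}, with $\Lambda_0=0$, we find
\[
\frac{\Lambda_l}{n}\int\tr h=\sum_j(\Lambda_j-\Lambda_l)\|\phi_j\|^2
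=\Lambda_l^2\sum_{j\ne l}\frac{\|T(\beta)_j\|^2}{\Lambda_j-\Lambda_l},
\]
which is \eqref{trace}.

Under the additional assumptions, \eqref{first} shows that
\[
(l+1)(A+1)^{-1}\phi=\phi-(A+1)^{-1}(A-l)\phi
\]
is bounded in $L^2$. Hence $\|\phi\|_{H^{-1}}\to0$. By \eqref{eqphi},
$\Lambda_l^{-1}(1-\Delta)\phi=\phi+o(1)$ in $L^2$. Apply to this the operator
$\sigma^{ab}\nabla_a\nabla_b(1-\Delta)^{-1}$, which has order $0$ and principal
symbol $-\sigma$. This gives \eqref{symb}.
\end{proof}

We now exhibit the cancellation between the degrees $l+r$ and $l-r$ in $S_l$.

\begin{lemma}\label{cancel}
Along an admissible sequence with $l\to\infty$ and $l\|E\|\to0$, we have
$S_l(T(\sigma))\to0$ for every fixed $\sigma\in L^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cancel}]
Since $|c_j|\le1$,
\begin{equation}\label{cont}
|S_l(u)-S_l(v)|\le\|u-v\|\,(\|u\|+\|v\|).
\end{equation}
By Lemma \ref{basic} and density, we may therefore take $\sigma$ smooth, and it
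suffices to prove $S_l(B\phi)\to0$ for a self-adjoint choice of $B=\Op(\sigma)$.
Put $a_j=\|(B\phi)_j\|^2$ and
\[
G(t)=\sum_je^{\ii t(j-l)}a_j=\<e^{\ii t(A-l)}B\phi,B\phi\>.
\]
Fix $t$, and let $B_t=e^{\ii tA}Be^{-\ii tA}$. By \eqref{first},
$\|(A-l)\phi\|\to0$, so $e^{\ii t(A-l)}\phi=\phi+o(1)$. Hence
\[
G(t)=\<B_te^{\ii t(A-l)}\phi,B\phi\>=\<B_t\phi,B\phi\>+o(1).
\]
Both $B$ and $B_t$ are self-adjoint, and $[B,B_t]$ has order $-1$ by Proposition
\ref{psi}. As $\|\phi\|=1$ and $\|\phi\|_{H^{-1}}\to0$, we get
\[
2\,|\mathrm{Im}\,G(t)|\le|\<[B,B_t]\phi,\phi\>|+o(1)\to0.
\]
Also $|G(t)|\le\|B\|^2$. By dominated convergence, for each fixed $r\ge1$,
\[
a_{l+r}-a_{l-r}=\frac1\pi\int_0^{2\pi}\mathrm{Im}\,G(t)\,\sin(rt)\,dt\to0.
\]
Since $c_{l\pm r}\to\pm\frac1{2r}$, the terms of $S_l(B\phi)$ with $|j-l|\le r_0$
have a sum tending to $0$, for each fixed $r_0$. The other terms contribute at
most $\|B\|^2/r_0$ in absolute value. Letting $r_0\to\infty$ proves the lemma.
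\end{proof}

\begin{proposition}\label{rigid}
Consider an admissible sequence in which each term has $E\ge0$ everywhere or
$E\le0$ everywhere. Assume one of the following:
\begin{enumerate}
\item $l$ is constant and $\|E\|_{L^\infty}\to0$;
\item $l\to\infty$, $l\|E\|_{L^\infty}\le C$ and $l\|E\|\to0$.
\end{enumerate}
Then $g=g_0$ for all but finitely many terms.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{rigid}]
Otherwise, by \eqref{w2p}, $\theta=\|E\|$ is positive along a subsequence. As $E$
is semidefinite, $|E|\le|\tr E|$, and $\tr E$ does not change sign. With
\eqref{mean}, this gives
\[
\theta^2\le\|E\|_{L^\infty}\Big|\int\tr E\Big|
\le C\|E\|_{L^\infty}\Big(\Big|\int\tr h\Big|+\theta^2\Big).
\]
In both cases $\|E\|_{L^\infty}\to0$, so the last term can be absorbed. Dividing
by $\theta^2$ and using \eqref{trace}, we obtain
\begin{equation}\label{contra}
1\le C\,l\|E\|_{L^\infty}\,\big|S_l\big(T(\beta/\theta)\big)\big|.
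\end{equation}
By \eqref{w2p}, $\beta/\theta$ is bounded in $W^{1,2}$. So the last factor in
\eqref{contra} is bounded, which is a contradiction in case (1). In case (2),
Rellich's theorem gives a subsequence along which $\beta/\theta$ converges in
$L^2$. By the bound for $T$, \eqref{cont} and Lemma \ref{cancel}, the last factor
then tends to $0$. This again contradicts \eqref{contra}.
\end{proof}

\section{Gap theorem in higher dimensions}\label{gap}

It remains to show that for large $s$ the condition \eqref{gapn} leads to case
(2) of Proposition \ref{rigid}. The conjugation used below is the one in
Weinstein's averaging method \cite{We}. Put
\[
\varepsilon_l=\frac{\Lambda_l}{\Lambda_{l-1}}-1,\qquad\text{so that}\quad
l\varepsilon_l\to2\quad\text{as }l\to\infty.
\]

\begin{proposition}\label{conc}
Consider an admissible sequence with $l\to\infty$ and
$1\le K_g\le1+\varepsilon_l$. Then, along a subsequence, $l\int\tr E$ tends to
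$0$ or to $2n(n-1)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{conc}]
We have $l\|E\|_{L^\infty}\le C$. Fix $p>n$. By \eqref{w2p}, along a subsequence
$lh$ converges to a tensor $H$, weakly in $W^{2,p}$ and strongly in $C^1$. Then
$l\beta\to-H$ uniformly. Moreover,
\[
l(K_g-1)=\kappa_{lh}+l\,O\big(|h||\nabla^2h|+|\nabla h|^2+|h|^2\big),
\]
and the error tends to $0$ in $L^p$. Taking weak limits on the bundle of tangent
planes gives $0\le\kappa_H\le2$ almost everywhere. We \emph{claim} that
\begin{equation}\label{claim}
\sup|1-\widehat H|\ge1.
\end{equation}

Fix $\eta>0$ and a smooth tensor $\sigma$ with $\sup|\sigma-H|\le\eta$. In this
proof, $O(\eta)$ denotes a sequence whose $L^2$ norms have upper limit at most
$C\eta$, with $C$ independent of $\eta$ and $\sigma$. By Lemma \ref{basic},
\[
T(l\beta)=\psi+O(\eta),\qquad\text{where }\psi=\Op(\sigma)\phi.
\]
The sequence $(A-l)\psi=\Op(\sigma)(A-l)\phi+[A,\Op(\sigma)]\phi$ is bounded in
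$L^2$. The multiplier in \eqref{first} has norm at most $1$ and satisfies
\[
\frac{l+n-1}{A+l+n-1}-\frac12=\frac{n-1-(A-l)}{2(A+l+n-1)}.
\]
It therefore sends $\psi$ to $\frac12\psi+o(1)$, and \eqref{first} becomes
\begin{equation}\label{eff}
(A-l)\phi=\tfrac12\Op(\sigma)\phi+O(\eta).
\end{equation}

Regard $\widehat\sigma$ as a flow-invariant function on the unit tangent bundle.
The function $b=-\frac12(\sigma+\widehat\sigma)$ has mean zero on every orbit. So
\[
q=\frac1{2\pi}\int_0^{2\pi}t\,(b\circ\Phi_t)\,dt
\]
is a smooth real solution of $Xq=b$. Let $U=\Op(e^{\ii q})$. By Proposition
\ref{psi}(3), we can arrange that $\|U\|\le2$, by composing $U$ with the
projection onto the harmonics of degree above a fixed large number. This changes
$U$ by a smoothing operator. Since $\|\phi\|_{H^{-1}}\to0$, Proposition
\ref{psi} gives
\[
\|U\phi\|\to1,\qquad\|U\phi\|_{H^{-1}}\to0,\qquad
[A,U]\phi=\Op(b)U\phi+o(1).
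\]
Combining this with \eqref{eff}, we find
\begin{align*}
\big(A-l+\tfrac12\big)U\phi&=U(A-l)\phi+[A,U]\phi+\tfrac12U\phi\\
&=\tfrac12\Op(1-\widehat\sigma)\,U\phi+O(\eta).
\end{align*}
The spectrum of $A$ consists of integers, so the left side has norm at least
$\frac12\|U\phi\|$. Estimating the right side by Proposition \ref{psi}(3) and
passing to the limit gives
\[
1\le\sup|1-\widehat\sigma|+C\eta\le\sup|1-\widehat H|+(C+1)\eta.
\]
As $\eta$ is arbitrary, \eqref{claim} follows.

By Lemma \ref{dich}, $\widehat H$ is the constant $0$ or $2$. The geodesic flow
preserves the Liouville measure, so this constant equals $-\frac1n\int\tr H$.
Since $l\|E\|^2\to0$, estimate \eqref{mean} shows that
$l\int\tr E\to n(n-1)\widehat H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{High}]
The case of constant curvature was explained in the introduction. So if the
theorem fails, there is a sequence of minimal submanifolds $(M,\tilde g)$ with
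\[
0<K_{\min}<K_{\max},\qquad K_{\min}/K_{\max}\to1,
\]
such that no $K(n,s)$ lies in $(K_{\min},K_{\max})$. We pass to the universal
covers, which are closed. The Gauss equation gives $Ric\le(n-1)\tilde g$, so
$K_{\min}\ge1$ would force $K\equiv1$. Hence $K_{\min}<1=K(n,1)$, and each term
satisfies \eqref{gapn} for some $s\ge1$. Along a subsequence, one of two cases
occurs.

Case 1: $s$ is constant. We may assume that $K_{\min}$ tends to a number
$c\in[K(n,s+1),K(n,s)]$. By Lemma \ref{gauge}, we may also assume that the
metrics $g=c\tilde g$ are gauged. Each has $n/c$ as an eigenvalue. As $g\to g_0$
uniformly, the min-max principle shows that $n/c$ is an eigenvalue of $g_0$. Thus
$c=K(n,l)$ with $l=s$ or $l=s+1$. The sequence $(g,\phi,l)$ is admissible, and
$K_g-1$ has one sign and tends uniformly to $0$. Proposition \ref{rigid}(1) gives
$g=g_0$, contrary to $K_{\min}<K_{\max}$.

Case 2: $s\to\infty$. Put $l=s+1$ and $g=K(n,l)\tilde g$, so that
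$1\le K_g\le1+\varepsilon_l$. By Lemma \ref{gauge}, we may assume that
$(g,\phi,l)$ is admissible. We have $E\ge0$ and $l\|E\|_{L^\infty}\le C$.
Proposition \ref{conc} leaves two possibilities.

(a). Suppose $l\int\tr E\to0$. Then
\begin{equation}\label{interp}
l^2\|E\|^2\le l\|E\|_{L^\infty}\cdot l\Big|\int\tr E\Big|\to0,
\end{equation}
and Proposition \ref{rigid}(2) gives $g=g_0$, a contradiction.

(b). Suppose $l\int\tr E\to2n(n-1)$. We normalize at the other end of the gap, by
setting $g'=(1+\varepsilon_l)g=K(n,l-1)\tilde g$. The sequence $(g',\phi,l-1)$ is
admissible, and $K_{g'}\le1$. Its tensor
\[
E'=Ric_{g'}-(n-1)g'=E-(n-1)\varepsilon_lg
\]
satisfies $E'\le0$ and $l\|E'\|_{L^\infty}\le C$. Since $l\varepsilon_l\to2$, we
also have $l\int\tr E'\to0$. Hence \eqref{interp} holds for $E'$, and Proposition
\ref{rigid}(2) gives $g'=g_0$. This contradiction completes the proof.
\end{proof}

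\end{document}
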